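\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Cz}{\mathbb C}\newcommand{\Qz}{\mathbb Q}
\newcommand{\Rz}{\mathbb R}\newcommand{\Zz}{\mathbb Z}
\newcommand{\Nz}{\mathbb N}\newcommand{\Pz}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\fs}{\mathfrak s}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\newcommand{\lot}{\otimes^{L}}
\newcommand{\Res}{\operatorname{Res}}\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Hdg}{\operatorname{Hdg}}\newcommand{\Perf}{\operatorname{Perf}}
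\newcommand{\im}{\operatorname{im}}\newcommand{\map}{\operatorname{map}}
\newcommand{\tp}{\mathrm{top}}\newcommand{\pt}{\mathrm{pt}}

\title[Operator ideals and Hodge classes]{Operator ideals, Hodge classes and analytic cycles of slow growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle \tableofcontents

\section{Introduction}
Cuntz's bivariant $K$-theory of locally convex algebras \cite{Cu} applies in particular to the coordinate ring $\Cz[X]$ of an affine variety, with the fine topology. The theory is built on the algebra $\cK$ of rapidly decreasing matrices. Cuntz and Thom \cite{CT} found that it becomes computable when $\cK$ is enlarged to a Schatten ideal $\cL_p$, $p>1$: the algebraic functor $K_0(?\hot\cL_p)$ is diffotopy invariant and agrees with the stabilized topological theory. Corti\~nas and Thom \cite{CoT} extended the comparison to higher $K$-theory. These methods do not reach $\cK$, and it has remained unclear what is lost by the enlargement. The question of diffotopy invariance for $\cK$ is raised again in \cite{DM}.

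We show here that what is lost is Hodge theory. Let $X\subset\Cz^N$ be a smooth affine variety and put
$$\Hdg^k(X)=H^{2k}(X,\Qz)\cap F^kH^{2k}(X,\Cz),$$
where $F$ is Deligne's Hodge filtration. For an algebra $\cJ$ of compact operators, consider the Chern character
$$\ch:K_0(\Cz[X]\otimes\cJ)\otimes\Qz\to H^{\rm ev}(X,\Qz).$$
For the finite matrices its image is spanned by the algebraic cycles. We prove that for $\cL_p$ the map is onto, and that for $\cK$ its image is exactly $\bigoplus_k\Hdg^k(X)$ (Theorem \ref{mainK}).

From this we obtain our main result, in which $K$-theory does not appear. The growth of an effective analytic cycle $W\subset X$ of dimension $d$ is measured by the degree function
$$\nu(W,R)=R^{-2d}\int_{W\cap\{|x|<R\}}(dd^c|x|^2)^d .$$
By a theorem of Stoll \cite{St}, $W$ is algebraic if and only if $\nu(W,R)$ is bounded. We prove (Theorem \ref{mainC}) that \emph{a positive multiple of every Hodge class on $X$ is the class of an analytic cycle with
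$$\nu(W,R)=O\big((\log R)^M\big)$$
for some $M$. Every other rational class of even degree has a multiple represented by a cycle of polynomial growth, and cannot be represented with growth below a fixed power of $R$.} This applies to a Hodge class on any smooth projective variety, restricted to any affine open subset. The Hodge conjecture is equivalent to the assertion that $M=0$ is possible for such classes. Thus it holds up to a power of the logarithm, and this property characterizes the Hodge classes on $X$. We do not prove the Hodge conjecture itself, and our argument gives no value for $M$.

The idea of approaching Hodge classes through growth is due to Griffiths \cite{Gr}. By Grauert's theorem, analytic cycles span $H^{\rm ev}(X,\Qz)$. Griffiths proposed to show first that cycles of finite order suffice, and then to relate the order to the Hodge type. He and Cornalba developed this programme in \cite{CG}, in particular for divisors. As far as we know, neither of the two existence statements above was known in higher codimension.

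The key step is a homotopy invariance theorem for an algebra $\cG\subset\cK$ of matrices with quasi-exponential decay. As in \cite{CoT}, it concerns the fibre of the Chern character from $K$-theory to negative cyclic homology. The infinite repetition in \cite{CT} uses $2^n$ copies of an element of size $2^{-n}$, and this forces the harmonic series into the ideal. We replace the $2^n$ copies by a single $2^n$-th power. The resulting sum converges on functions of two variables that vanish on both axes, and Goodwillie's theorem shows that this is enough. We also need to know that the purely algebraic cyclic homology of a $\cG$-stabilized algebra is a continuous cyclic homology. Cycles are then obtained as random degeneracy loci. Some genericity is to be expected here, since Bezout's estimate fails for individual transcendental cycles \cite{CSh}.

The decay condition defining $\cG$ comes from the gaseous theory of Clausen and Scholze. Their ``modified Hodge conjecture'' compares the $K$-theory of nuclear modules on a complex manifold with Deligne cohomology, see \cite{Cl}, \cite{Ji}. That conjecture and Karoubi's multiplicative $K$-theory \cite{Ka} suggest the auxiliary results of sections \ref{secHH} and \ref{secHI}, which we prove directly. On an open manifold the conjecture involves no condition at infinity, so it sees neither Deligne's filtration nor the growth of cycles. The descent argument in \ref{secproj} is modelled on the proof of GAGA in \cite{CS}. The use of simplices of points in \ref{secproof} comes from semi-topological $K$-theory \cite{FW}, \cite{Bl}.

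\section{Stabilized algebras}
\subsection{Definitions}
An index set is a nonempty subset $S$ of some $\Nz^r$. A function $\mu$ on $S$ \emph{decays} if $|\mu(s)|\le C\exp(-|s|^\varepsilon)$ for some $C,\varepsilon>0$. These functions form a space $\fs(S)$, and we put $\fs=\fs(\Nz)$. Decay is preserved by square roots and by multiplication with functions of polynomial growth. A map $f:S\to T$ of polynomial growth induces $f_*:\fs(S)\to\fs(T)$ by summation over the fibres. There are bijections $\Nz^r\cong\Nz$ of polynomial growth in both directions.

Let $V$ be an increasing union of Banach spaces. A subset is bounded if it is bounded in one of them. We write $\ell^\infty(S,V)$ for the bounded maps $S\to V$, and $\fs(S,V)$ for the products of such maps with decaying functions.

\begin{definition}
An admissible space is the union of a sequence of Hilbert spaces $V_1\subset V_2\subset\dots$ whose inclusions are compact with decaying singular values. An admissible algebra is an admissible space with a bounded associative multiplication.
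\end{definition}

Examples are $\fs$, all spaces of countable dimension, and the space $\cO(Z)$ of germs of holomorphic functions along a compact subset $Z$ of a complex manifold. For $\cO(Z)$, take Bergman spaces of shrinking neighbourhoods and estimate the singular values by Taylor expansion. The same applies to sections of vector bundles. We put $V\hot W=\bigcup V_n\otimes_2W_n$, with the Hilbert tensor product. Then $\fs(S)\hot V=\fs(S,V)$ and $\cO(Z)\hot\cO(Z')=\cO(Z\times Z')$.

Each inclusion $V_n\to V_{n+1}$ factors through $\fs$. Hence $V$ is an inductive limit of copies of $\fs$, and several proofs below reduce to $V=\fs$ for this reason. For instance, \emph{$V\hot\,?$ preserves exact complexes of admissible spaces}. Indeed, bounded sets of cycles lift to bounded sets, by the theorems of Baire and Banach, and this settles the case $V=\fs$.

\subsection{The algebra $\cG$}
Let $\cG=\fs(\Nz^2)\subset\cK$, with matrix multiplication. It is a union of Banach algebras. We write $\cG(V)=\cG\hot V$ and $\cG(Z)=\cG(\cO(Z))$, and call algebras of the form $\cG(B)$ stable. For an algebra $R$ we put $R^+=\Qz\oplus R$.

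Let $A$ be a unital admissible algebra and $R=\cG(A)$. We regard strictly positive sequences $\lambda\in\fs$ as diagonal elements of $R$. An $R$-module $N$ is called smooth if each $\lambda$ acts injectively and $N=\bigcup\lambda N$. The module of columns $\fs(\Nz,U)$ is smooth for every unital $A$-module $U$ with bounded action.

\begin{lemma}\label{flat}
(a) $R\lot_{R^+}N=N$ for smooth $N$. In particular $R$ is $H$-unital.

(b) $\fs(\Nz,W\hot A)\lot_{R^+}\fs(\Nz,U)=W\hot U$ for admissible $W$ and $U$, where the first factor consists of rows.
\end{lemma}
\begin{proof}
If $\kappa=(\lambda+\lambda')^{1/2}$, then $\lambda,\lambda'\in\kappa R$. So $R$ is the directed union of the free modules $\lambda R^+$, which gives (a). For (b), reduce to $W=\fs$, where the first factor is $R$.
\end{proof}

If $R$ is an ideal in a unital algebra $\Lambda$, then $H$-unitality gives $\Lambda\lot_{R^+}R=R$. Hence derived tensor products of smooth $\Lambda$-modules are the same over $\Lambda$ and over $R^+$. Everything so far holds for real scalars too.

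\subsection{Infinitesimal $K$-theory}
By $HH$, $HC$, $HN$, $HP$ we denote Hochschild, cyclic, negative and periodic cyclic homology, formed with algebraic tensor products over $\Qz$. A superscript $\Cz$ indicates tensor products over $\Cz$, and a superscript $\tp$ indicates $\hot$. Let $E$ be the fibre of the Chern character from rationalized nonconnective $K$-theory to $HN$. It is a localizing invariant. We use the following facts.

\begin{theorem}\label{facts}
(a) $E$ and $HP$ take all extensions of $\Qz$-algebras to fibre sequences \cite{Co}, \cite{CQ}. So does $HH$ if the ideal is $H$-unital \cite{Wo}.

(b) $E$ and $HP$ take a map of simplicial $\Qz$-algebras which is bijective on $\pi_0$ to an equivalence \cite{Go}.

(c) A localizing invariant preserves a homotopy pullback $P=P_1\times_{P_{12}}P_2$ of differential graded algebras if $P_1\lot_PP_2\to P_{12}$ is a quasi-isomorphism \cite{LT}.
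\end{theorem}

If $B$ is an algebra over a commutative ring, each unit $u$ of that ring gives a natural map $E_q(B)\to E_{q+1}(B)$, $z\mapsto z\cdot[u]$, with $[uv]=[u]+[v]$. The functors $E$, $HP$ and $K_q$ for $q\le0$ are split exact and $M_2$-stable. If $B$ is stable, a renumbering turns the corner inclusion $B\to\cG(B)$ into $B\to M_2B$. We therefore identify the values of these functors on $B$ and on $\cG(B)$.

\section{Hochschild homology of a stable algebra}\label{secHH}
\subsection{Infinite sums}
Up to Theorem \ref{HH} the scalars are real. Let $\cS$ be the category of index sets and maps of polynomial growth. For an index set $P$ and a presheaf $G$ of $\Qz$-vector spaces on $\cS$, let $\Theta(P,G)$ be the bar complex
$$\Theta_n(P,G)=\bigoplus_{S_0\to\dots\to S_n}G(S_n)\otimes_\Qz\fs(S_0\times P).$$
It is exact in $G$. For the free presheaf $h_T=\Qz[\cS(-,T)]$ it is a resolution of $\fs(T\times P)$.

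Given $\rho\in\fs(T)$ and $\tau:G\to G'(-\times T)$, the formula
$$(S_\bullet,g,\mu)\mapsto(S_\bullet\times T,\tau g,\mu\otimes\rho)$$
defines a chain map $\Theta(P,G)\to\Theta(P,G')$. Let $[\rho,\tau]$ be the induced map in homology. It is $\Qz$-bilinear in $\rho$ and $\tau$. For $f:T'\to T$ and $\rho\in\fs(T')$, the prism homotopy of the natural transformation $1\times f$ gives
\begin{equation}\label{push}
[f_*\rho,\tau]=[\rho,f^*\tau].
\end{equation}
In particular, we can split $T$ into finitely many pieces and renumber them.

\begin{lemma}\label{scalars}
The map $g\otimes\mu\mapsto\sum_sg(s)\mu(s,\cdot)$ is a quasi-isomorphism $\Theta(P,\ell^\infty)\to\fs(P)$.
\end{lemma}
\begin{proof}
Call $G$ locally zero if every section vanishes on the pieces of some finite partition. Such a $G$ is a quotient of a sum of presheaves $h_T/\bigoplus h_{T_i}$, where $T=\coprod T_i$ is a finite partition. These are locally zero and have acyclic $\Theta$. Subpresheaves of locally zero presheaves are locally zero. So $G$ has a resolution by such sums, and $\Theta(P,G)$ is acyclic.

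The quotient of $\ell^\infty$ by the constant presheaf $\Qz=h_\pt$ maps onto $G(S)=(\Rz/\Zz)^S\otimes\Qz$, with locally zero kernel. For this $G$, take $T=\Nz$, $\rho_k=2^{-k}$ and $(\tau g)(s,k)=2^kg(s)$. Splitting off $k=0$ gives
$$[\rho,\tau]={\rm id}+[\rho/2,2\tau]={\rm id}+[\rho,\tau].$$
Hence $\Theta(P,G)$ is acyclic as well.
\end{proof}

A bounded family $(a_t)_{t\in T}$ of operators between Banach spaces $V$ and $V'$ defines $a:\ell^\infty(-,V)\to\ell^\infty(-\times T,V')$.

\begin{lemma}\label{sums}
If $T=\Nz$ and $\lambda\in\fs$ is strictly positive, then $[\lambda,a]$ is the map induced by the operator $\sum\lambda_ja_j$.
\end{lemma}
\begin{proof}
We first show that $[\rho,\phi a]=[\phi\rho,a]$ for any $T$ and $\phi\in\ell^\infty(T)$. For indicator functions this follows from (\ref{push}). In general we may assume $0\le\phi\le1$. Write $\phi_0=\phi$ and $\phi_k=\epsilon_k+\phi_{k+1}/2$, where $\epsilon_k$ has values in $\{0,\frac12\}$ and $\phi_k$ in $[0,1]$. On $T\times\Nz$ we have
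$$[2^{-k}\rho,\phi_ka]=[2^{-k}\rho,\epsilon_ka]+[2^{-k-1}\rho,\phi_{k+1}a].$$
Cancelling gives $[\rho,\phi a]=[2^{-k}\epsilon_k\rho,a]$. By (\ref{push}) for the projection to $T$, this is $[\phi\rho,a]$.

Now put $\rho_j=\sum_{i\ge j}\lambda_i$ and $b_j=\rho_j^{-1}\sum_{i\ge j}\lambda_ia_i$. Then $\rho$ decays, $b$ is bounded, and $b_j=(\lambda_j/\rho_j)a_j+(\rho_{j+1}/\rho_j)b_{j+1}$. So $[\rho_j,b_j]=[\lambda,a]+[\rho_{j+1},b_{j+1}]$. Cancelling again shows that $[\lambda,a]$ is induced by $\rho_0b_0$.
\end{proof}

\begin{proposition}\label{theta}
Summation is a quasi-isomorphism $\Theta(P,\ell^\infty(-,\fs))\to\fs(\Nz\times P)$.
\end{proposition}
\begin{proof}
Every homology class is in the image of the map induced by $\lambda^2:\ell^\infty(\Nz)\to\fs$, for some strictly positive $\lambda\in\fs$. Let $e_j$ be the standard basis of $\fs$. Consider the chain maps
$$\Theta(P,\ell^\infty(-\times\Nz))\xrightarrow{\alpha}\Theta(\Nz\times P,\ell^\infty)\xrightarrow{\beta}\Theta(P,\ell^\infty(-,\fs)),$$
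\begin{align*}
\alpha(S_\bullet,g,\mu)&=(S_\bullet\times\Nz,\ g(s,j),\ \mu(s,p)\lambda_j\delta_{jj'}),\\
\beta(S_\bullet,g,\mu)&=(S_\bullet\times\Nz,\ g(s)\lambda_{j'}e_{j'},\ \mu(s,j',p)).
\end{align*}
By (\ref{push}) for the diagonal of $\Nz^2$, the composite induces $[\lambda,a]$ with $a_j(v)=\lambda_jv_je_j$. By Lemma \ref{sums} this is the map induced by $\lambda^2$. So every class is in the image of some $\beta$. By Lemma \ref{scalars}, the source of $\beta$ has homology $\fs(\Nz\times P)$, in degree zero. On it, $\beta$ followed by summation is multiplication by $\lambda$. These maps are injective and their images exhaust $\fs(\Nz\times P)$.
\end{proof}

\subsection{The trace}
\begin{proposition}\label{F}
For admissible $V$, the trace identifies $H_*(\cG^+,\cG(V))$ with $V$, placed in degree zero.
\end{proposition}
\begin{proof}
We may take $V=\fs$. Put
$$L(S)=\fs(S\times\Nz),\quad L'(T)=\fs(\Nz,\ell^\infty(T,V)),\quad M(S,T)=\fs(S,\ell^\infty(T,V)).$$
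Matrix multiplication gives $L(S)\lot_{\cG^+}L'(T)=M(S,T)$ by Lemma \ref{flat}(a), since $L(S)$ is a summand of $\cG$. It gives $L'\lot_{\cS}L=\cG(V)$ by Proposition \ref{theta}. By cyclic invariance, $H_*(\cG^+,\cG(V))$ is therefore the homology of the Hochschild complex
$$C_n=\bigoplus_{S_0\to\dots\to S_n}M(S_0,S_n).$$
Let $\cP$ be the $\Qz$-linear category spanned by the operators $\mu\mapsto f_*(\phi\mu)$ with $\phi$ bounded. It acts on $L$ and $L'$ compatibly with both multiplications. So this isomorphism factors through $H_*(\cP,M)$.

For a chain with composite $f:S_0\to S_n$, let $M_f$ be the kernel of the surjection $M(S_0,S_n)\to\fs(S_0,V)$, $m\mapsto m(s,f(s))$. The $M_f$ form a subcomplex $C'$. Since $\cS$ has a final object, $C/C'$ is a resolution of $V$, by the trace. It remains to show that $H_*(C')\to H_*(\cP,M)$ vanishes.

Regard $M_f$ as a bimodule over $\ell^\infty(S_n)$, where $\phi$ acts on $m(s,t)$ by $\phi(f(s))$ and by $\phi(t)$. Form the bisimplicial vector space
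$$B_{p,q}=\bigoplus_{S_0\to\dots\to S_p}M_f\otimes\ell^\infty(S_p)^{\otimes q},$$
whose columns are Hochschild complexes. Its diagonal maps to the Hochschild complex of $\cP$ by
$$(f_1,\dots,f_n;m;\phi_1,\dots,\phi_n)\mapsto(a_1,\dots,a_n;m),\quad a_i\mu=(f_i)_*\big((\phi_i\circ f_n\cdots f_i)\,\mu\big).$$
The map from $C'$ factors through this diagonal, by taking all $\phi_i=1$. So it suffices to show that the columns are acyclic.

Choose an injection $\iota:S_p\to\Nz$ of polynomial growth and put $\phi=1/(1+\iota)$. As $\ell^\infty(S_p)$ is commutative, multiplication by $\phi(f(s))-\phi(t)$ is zero on Hochschild homology. For $t\ne f(s)$ the inverse of this function is bounded by a polynomial in $|s|$. Hence it acts invertibly on $M_f$, and the homology vanishes.
\end{proof}

\begin{theorem}\label{HH}
For every unital admissible complex algebra $A$, the generalized trace $HH(\cG(A))\to HH^\tp(A)$ is a quasi-isomorphism. The same follows for $HC$, $HN$ and $HP$.
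\end{theorem}
\begin{proof}
Since $\Cz$ is separable over $\Rz$, we may form $HH^\tp(A)$ over $\Rz$. Put $R=\cG(A)$. By $H$-unitality, $HH(R)=H(R^+,R)$. For a bimodule $N$ the trace maps $H(R^+,\cG(N))$ to $H^\tp(A,N)$. The completed bar resolution of $A$ has a bounded contraction, so it suffices to treat $N=A\hot V\hot A$. The target is then $A\hot V$. By Lemma \ref{flat}(b), $\cG(N)=\cG(A\hot V)\lot_{\cG^+}R$. Cyclic invariance, Lemma \ref{flat}(a) and Proposition \ref{F} give
$$H(R^+,\cG(N))=H\big(\cG^+,R\lot_{R^+}\cG(A\hot V)\big)=A\hot V,$$
and this identification is the trace.
\end{proof}

\section{Homotopy invariance theorem}\label{secHI}
We write $E(Z)=E(\cG(Z))$. If $Q\subset\Cz^n$ is compact and convex, the homotopy formula for $HP^\tp$ and Theorem \ref{HH} give
\begin{equation}\label{HP}
HP(\cG(Z\times Q))=HP(\cG(Z)).
\end{equation}
Both $K$-theory and the fibre $HC[1]$ of $HN\to HP$ commute with inductive limits. Hence, for compact convex neighbourhoods $Q_i$ shrinking to $Q$,
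\begin{equation}\label{cont}
E(Z\times Q)=\varinjlim E(Z\times Q_i).
\end{equation}

\subsection{Residues}
Let $B$ be an admissible algebra. To $f=\sum f_n\lambda^n\in\cO(S^1)\hot B$ we attach the Toeplitz matrix $T_f=(f_{i-j})$. These matrices and $\cG(B)$ span an algebra $\cT$, and we have an extension
$$0\to\cG(B)\to\cT\to\cO(S^1)\hot B\to0.$$
We denote its boundary map by $\Res$, with the sign fixed by (a) below. For stable $B$ it takes values in $E_*(B)$. Let $\bar D$ be the closed unit disc.

\begin{lemma}\label{res}
(a) For $z\in E_q(\cO(\bar D)\hot B)$ and $|a|<1$, the class $\Res(z\cdot[\lambda-a])$ is the image of the value $z(a)\in E_q(B)$. The same holds for $HP$.

(b) If $w$ is a class over the annulus $\frac12\le|\lambda|\le1$, then $\Res w(\lambda)=\Res w(\lambda/2)$.
\end{lemma}
\begin{proof}
(a) By split exactness we may assume that $B$ is unital. Then $\lambda-a$ is an endomorphism of the functor $\Perf(\cO(\bar D)\hot B)\to\Perf(\cT)$. The exact sequence
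$$0\to\cT\xrightarrow{T_\lambda-a}\cT\xrightarrow{\sum_ia^ie_{0i}}e_{00}\cT\to0$$
shows that its cone is evaluation at $a$, followed by the inclusion of $\Perf(B)=\langle e_{00}\cT\rangle$. In a localization sequence, the boundary of the product with an endomorphism that becomes invertible in the quotient is given by its cone. The quotient of $\Perf(\cT)$ by $\Perf(B)$ maps to $\Perf(\cO(S^1)\hot B)$, and (a) follows.

(b) Let $\Delta={\rm diag}(2^j)$ and $J=\{a: a\Delta\in\cG(B)\}$. The entries of $T_{fg}-T_fT_g$ are $\sum_{l\ge1}f_{i+l}g_{-l-j}$. So the Toeplitz matrices of functions on the annulus form, together with $J$, an extension with ideal $J$. It maps to $\cT$ by $t\mapsto t$ and by $t\mapsto\Delta^{-1}t\Delta$. On symbols these maps are $f(\lambda)$ and $f(\lambda/2)$. On $J$ they are the two corners of the homomorphism $M_2J\to M_2\cG(B)$ given by conjugation with ${\rm diag}(1,\Delta)$. Hence they agree on $E_*(J)$.
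\end{proof}

\begin{corollary}\label{bott}
For $d\ge0$ there is $b_d\in K_{-2d}(\cG)$ with nonzero Chern character in $HP_{-2d}(\cG)=\Cz$.
\end{corollary}
\begin{proof}
For a torus $T=(S^1)^r$, the group $HP(\cG(T))$ is de Rham cohomology. The map $\Res$ kills classes that do not depend on the last variable. By Lemma \ref{res}(a) it is therefore a nonzero multiple of integration over that variable. Take a holomorphic vector bundle near $(S^1)^{2d}$ with nonzero top Chern character, and apply the $K$-theoretic boundary map $2d$ times.
\end{proof}

\subsection{Germs}
Fix $Z$. Let $I_n\subset\cG(Z\times\{0\})$, with $0\in\Cz^n$, be the ideal of germs that vanish for $x_1=\dots=x_n=0$. It is a functor of the pointed set $\{*,1,\dots,n\}$, by substitution of variables with $x_*=0$. Evaluation on the simplicial circle gives a simplicial algebra $I_\bullet$ with $I_0=0$.

\begin{lemma}\label{realize}
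The realization $|E(I_\bullet)|$ is contractible.
\end{lemma}
\begin{proof}
Near $Z\times\{0\}$, a matrix over $I_n$ has small norm in a Banach subalgebra of $M_r(\cG)$. So $I_n$ is a radical ring and $K_0(I_n)=0$. For $q<0$, the boundary map $K_{q+1}(I_n[\lambda^{\pm1}])\to K_q(I_n)$ of the algebraic Toeplitz extension is onto. It factors through $K_{q+1}(\cO(S^1)\hot I_n)$, which is a group of the same kind for $Z\times S^1$. By induction, $K_q(I_n)=0$ for all $q\le0$.

Let $P$ be the simplicial ring $I_\bullet^+$. A matrix over $P_n$ is invertible as soon as it is invertible over $\pi_0P=\Qz$. So $GL(P_\bullet)$ is the monoid of homotopy invertible matrices by which $K(P)$ is defined, see \cite{Go}. As the plus construction commutes with realization, and the negative groups vanish, $|K(P_\bullet)|=K(P)$.

Relative to $\Qz$, periodic homology vanishes on each $P_n$ by (\ref{HP}), and on $P$ by \ref{facts}(b). So relative $HN$ equals $HC[1]$ in both cases and commutes with realization. Hence $|E(I_\bullet)|$ is the fibre of $E(P)\to E(\Qz)$, which vanishes by \ref{facts}(b).
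\end{proof}

Let $\rho$ be the automorphism $f(x)\mapsto f(x/2)$ of $I_n$, and put $\sigma=2\rho_*$. Write the variables as $(x,y)\in\Cz\times\Cz^{n-1}$. Let $R\subset I_n$ be the ideal of germs that vanish for $x=0$ and for $y=0$.

\begin{lemma}\label{swindle}
The operator $1-\sigma$ is invertible on $E_*(R)$.
\end{lemma}
\begin{proof}
Let $R'$ be the algebra of decaying sequences $(f_k)_{k\ge1}$ in $R$, and $\Sigma:R'\to\cG(R)$ the diagonal embedding. Both $R$ and $R'$ are stable. Put
$$\psi(f)_k=f(\lambda x,2^{-k}y),\qquad u_k=(1-2^{-k}/\lambda)^{2^k}.$$
Since $f(x,0)=0$, this defines a homomorphism $\psi:R\to\cO(\bar D)\hot R'$. The functions $u_k^{\pm1}$ are uniformly bounded near $S^1$, and for $k\ge2$ near $\frac12\le|\lambda|\le1$. So $u=(u_k)$ is an invertible central multiplier, and we can define
$$S(z)=\Sigma_*\Res(\psi_*z\cdot[u]).$$
By naturality $S$ commutes with $\sigma$. We have
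$$\rho\psi(f)_k(\lambda)=\psi(f)_{k+1}(\lambda/2),\qquad u_k(\lambda)^2=u_{k+1}(\lambda/2).$$
By Lemma \ref{res}(b), $\sigma S(z)$ is therefore obtained from $S(z)$ by omitting the term $k=1$. Here we use that $E$ is additive on orthogonal sums and invariant under conjugation by the shift. Since $[u_1]=2[\lambda-\frac12]-2[\lambda]$ and $f(0,y)=0$, Lemma \ref{res}(a) shows that the omitted term is $2\rho_*z$. Thus $(1-\sigma)S=\sigma$, and $1+S$ is inverse to $1-\sigma$.
\end{proof}

\subsection{Convex sets}
\begin{theorem}\label{HI}
For compact convex $Q\subset\Cz^n$, the map $E(Z)\to E(Z\times Q)$ is an equivalence.
\end{theorem}
\begin{proof}
Let $\Psi_n$ be the cofibre of $1-\sigma$ on $E(I_n)$. Since $I_n/R=I_1\times I_{n-1}$, Lemma \ref{swindle} shows that $\Psi$ takes wedges of pointed sets to products. Its realization over the circle is therefore the suspension of $\Psi_1$. By Lemma \ref{realize}, $\Psi_1=0$, so $1-\sigma$ is invertible on $E_*(I_1)$.

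For $z\in E_q(Z)$, the class $z\cdot[e^x]$ lies in the summand $E_{q+1}(I_1)$ and is fixed by $\sigma$. Hence it is zero. By (\ref{cont}) it vanishes over some disc $|x|\le r$. Substituting $x=h/l$ for a large integer $l$, we obtain
$$z\cdot[e^h]=0\qquad\text{for all }h\in\cO(Z).$$
Apply this to $Z\times S^1$ and $h=\log(1-a/\lambda)$. By Lemma \ref{res}(a), the evaluations $E_*(Z\times\bar D)\to E_*(Z)$ at all interior points agree. So, for a compact neighbourhood $W$ of $[0,1]$ in $\Cz$, the evaluations at $0$ and $1$ agree on $E_*(Z\times W)$. This holds for every $Z$.

We may assume $0\in Q$. For each $Q_i$ in (\ref{cont}), multiplication maps $Q\times W$ to $Q_i$ if $W$ is small. Thus $E_*(Z\times Q_i)\to E_*(Z\times Q)$ factors through $E_*(Z)$. By (\ref{cont}), the split injection $E_*(Z)\to E_*(Z\times Q)$ is onto.
\end{proof}

\subsection{Projective varieties}\label{secproj}
Put $\Lambda_Q=\cO(Q)\oplus\cG(Q)$, where $\cO(Q)$ acts by scalar matrices. For a variety $Y$, let $E(Y;Q)$ be the fibre of $E(Y\otimes_\Cz\Lambda_Q)\to E(Y\otimes_\Cz\cO(Q))$. Define $HH(Y;Q)$ in the same way.

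\begin{theorem}\label{proj}
Let $Y$ be smooth and projective and $Q$ compact and convex. Then the maps
$$HH(Y;Q)\to HH^\Cz(Y)\otimes HH^\tp(\cO(Q)),\qquad E(Y;\pt)\to E(Y;Q)$$
are equivalences.
\end{theorem}
\begin{proof}
The first statement follows by Zariski descent from Theorem \ref{HH}, applied to $\Cz[V]\otimes\cO(Q)$ for affine open $V\subset Y$.

For the second, embed $Y$ in $\Pz^r$. Put $Y_i=\{y_i\ne0\}$ and $Z_i=\{|y_i|\ge|y_j|\text{ for all }j\}$. For nonempty $I\subset\{0,\dots,r\}$, the intersection $Z_I$ is a Stein compact in the affine variety $Y_I$. The $\Cz[Y_I]$-algebra $\cG(Z_I\times Q)$ defines a quasi-coherent sheaf on $Y_I$. Let $\cA_I$ be its direct image on $Y$, and let $\cA_\emptyset=\cO_Y\otimes\cG(Q)$.

The \v Cech complex $0\to\cA_\emptyset\to\bigoplus\cA_i\to\dots$ is exact. It suffices to check this after applying $R\Gamma(Y,\cO(l)\otimes\,?)$ for all $l$. The result is the cone of the map from $R\Gamma(Y,\cO(l))$ to the analytic \v Cech complex of the cover $(Z_i)$, tensored with $\cG(Q)$. It is acyclic by GAGA, Cartan's Theorem B and exactness of $\hot$.

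Let $V\subset Y$ be affine open and $R_I=\cA_I(V)$. These are smooth modules over $R_\emptyset$ on both sides. We claim that
$$R_I\lot_{R_\emptyset^+}R_J=R_{I\cup J}.$$
We may assume $I,J\neq\emptyset$ and form the product over $\Cz[V]\otimes(\Cz\oplus\cG(Q))$. By Lemma \ref{flat}(b), it is then the derived restriction to the diagonal of the sheaf on $Y_I\times Y_J$ given by $\cG(Z_I\times Z_J\times Q)$. Resolve the diagonal by algebraic vector bundles. By Theorem B, their analytic sections over $Z_I\times Z_J$ resolve $\cO(Z_{I\cup J})$. Exactness of $\hot$ gives the claim.

Thus $P_I=R_I^+$ is a homotopy cartesian cube, and $P_I\lot_{P_\emptyset}P_J=P_{I\cup J}$ by the claim and Lemma \ref{flat}(a). The functor $E$ preserves any such cube. To see this, let $P'$ and $P''$ be the homotopy limits of $P_I$ and of $P_{I\cup\{r\}}$ over nonempty $I\not\ni r$. Then \ref{facts}(c) applies to $P_\emptyset=P'\times_{P''}P_r$. The algebras $P'$ and $P''$ are idempotent over $P_\emptyset$, so tensor products over them agree with those over $P_\emptyset$. Hence induction on $r$ applies to the two smaller cubes with initial vertices $P'$ and $P''$.

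Excision and Zariski descent in $V$ now give $E(Y;Q)={\rm holim}_{I\ne\emptyset}E(Z_I\times Q)$. Apply Theorem \ref{HI}.
\end{proof}

\section{Analytic cycles}
\subsection{Definitions}
From now on, $X\subset\Cz^N$ is a smooth connected closed subvariety of dimension $m$. We fix $1\le k\le m$ and put $d=m-k$. A cycle is a locally finite sum of irreducible analytic subsets of dimension $d$, with nonnegative integer coefficients.

\begin{definition}
A cycle $W$ has polylogarithmic growth if $\nu(W,R)=O((\log R)^M)$ for some $M$. It has order zero if $\nu(W,R)=O(R^\varepsilon)$ for all $\varepsilon>0$, and finite order if this holds for some $\varepsilon$.
\end{definition}

We normalize $dd^c$ so that $dd^c\log|f|^2$ is the divisor of $f$. Put $X_R=X\cap\{|x|<R\}$ and $\beta=R^{-2}dd^c|x|^2$. For large $R$ the inclusion $X_R\subset X$ is a homotopy equivalence. The letter $C$ denotes constants independent of $R$. Since $X$ is algebraic, $\int_{X_{4R}}\beta^m\le C$.

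Cut-off functions $\chi(|x|/R)$ satisfy $\pm dd^c\chi\le C\beta$. Integration by parts gives the Chern--Levine--Nirenberg inequality
\begin{equation}\label{CLN}
\int_{X_{2R}}T\wedge(dd^cu)^j\wedge\beta^{i}\le C\sup_{X_{4R}}|u|^j\int_{X_{4R}}T\wedge\beta^{i+j}
\end{equation}
for closed positive currents $T$ and smooth plurisubharmonic $u$.

If $P$ is a holomorphic family of idempotents of rank one on a Hilbert space, then locally $P=w\otimes w'$ with holomorphic $w$ and $w'$. Hence
\begin{equation}\label{idem}
\log\|P\|^2\ge0,\qquad dd^c\log\|P\|^2\ge dd^c\log\|w\|^2\ge0.
\end{equation}

\subsection{Cycles from idempotents}
A class $\eta\in K_0(\Cz[X]\otimes\cJ)$ gives a topological $K$-class on each compact subset of $X$. This defines its Chern classes.

\begin{proposition}\label{cycles}
Let $\cJ$ be $\cG$, $\cK$ or $\cL_p$ with $p<\infty$, and let $\eta\in K_0(\Cz[X]\otimes\cJ)$. Then $c_k(\eta)$ is the class of a cycle of polylogarithmic growth, of order zero, or of finite order, respectively.
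\end{proposition}
\begin{proof}
Write $-\eta=[e]-[e_0]$. Here $e(x)=e_0+g(x)$ is an idempotent on $H=\ell^2(\Zz)$, the constant $e_0$ projects onto the indices $j\ge1$, and $g$ is a polynomial with coefficients in $\cJ$. Moving the origin of $\Zz$ changes $\eta$ by a trivial class, so we may assume that $-\eta$ has rank $1-k$.

Let $p_n$ and $q_n$ project onto $|j|\le n$ and $j>n$. Then
$$\|(1-p_n)g(x)\|\le\varepsilon_n(1+|x|)^C,$$
where $\varepsilon_n$ is decaying, rapidly decreasing, or $O(n^{-1/p})$, respectively. In the last case we choose the bases of $\im e_0$ and $\ker e_0$ by orthonormalizing the components of the singular vectors of the coefficients of $g$. Let $n=n(R)\ge k+2$ be minimal with
$$\|(1-p_n)g(x)\|\le\tfrac14,\qquad\|e(x)\|\le2^{n-2}\qquad\text{on }X_{4R}.$$
In each case $n(R)$ has the growth required of the cycle.

\emph{The cycle.} Let $\xi_{ij}$, for $i\ge1$ and $j\in\Zz$, be independent standard complex Gaussian variables. Put $c_{ii}=1$ and $c_{ij}=4^{-i-|j|}$ for $j\neq i$, and
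$$\ell_i(v)=\sum_jc_{ij}\xi_{ij}v_j,\qquad\|v\|_i^2=\sum_jc_{ij}^2|v_j|^2.$$
Define
$$\widetilde W=\{(x,[v])\in X\times\Pz(H): e(x)v=v,\ \ell_i(v)=0\text{ for all }i\}.$$
Write $\ell_i(v)/\xi_{ii}=v_i+(av)_i$. The event $\|q_na\|\le2^{-n}$ depends only on the rows $i>n$. By the Borel--Cantelli lemma it occurs almost surely for all large $n$. We fix $R$ and fix rows $i>n=n(R)$ for which it occurs.

Put $L=q_n+q_na$. On $X_{4R}$ we have $\|Leq_n-q_n\|\le\frac12$. So $L:\im e\to q_nH$ is onto, and its kernel $V$ is the image of the holomorphic idempotent
$$P=e-eq_n(Leq_n)^{-1}Le,\qquad\|P\|\le4^n.$$
As $L$ is a compact perturbation of $q_n$, the bundle $V$ has class $n-\eta$ and rank $r=n+1-k$. For $v\in V$ we have $q_nv=-q_nav$ and $(1-e_0)v=gv$. It follows that $\|p_nv\|\ge\|v\|/2$.

Let $\pi:\Pz(V)\to X_{4R}$ be the bundle of lines. Over $X_{4R}$, the set $\widetilde W$ is cut out of $\Pz(V)$ by the sections $\ell_1,\dots,\ell_n$ of $\cO(1)$. The coordinates $v_j$ with $|j|\le n$ have no common zero. By Sard's theorem the successive intersections are almost surely transversal, so $\widetilde W$ is smooth of dimension $d$. Its proper direct image $W$ is a cycle, whose class is the Segre class
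$$\pi_*\big(c_1(\cO(1))^{r-1+k}\big)=c_k(-V)=c_k(\eta).$$
Since $\widetilde W$ does not depend on $R$, this almost surely defines a cycle on all of $X$.

\emph{Its volume.} On $\Pz(V)$ put $\omega_0=dd^c\log\|v\|^2$ and $\omega_i=dd^c\log\|v\|_i^2$ for $1\le i\le n$. These forms are semipositive. The bound on $p_nv$ gives $\omega_i=\omega_0+dd^c\phi_i$ with $|\phi_i|\le Cn$. The expectation of $\log|\ell_i(v)|^2$ is $\log\|v\|_i^2$ plus a constant. By the Poincar\'e--Lelong formula, applied $n$ times as in \cite{SZ}, the expectation of $\nu(W,R)$ over the first $n$ rows is
$$\int_{\pi^{-1}X_R}\omega_1\wedge\dots\wedge\omega_n\wedge\beta^d .$$

We first bound the powers of $\omega_0$. At a unit vector $v$, the form $\omega_0$ is the sum of the Fubini--Study form of the fibre and a horizontal form $\theta_v\ge0$. The sum of the $\theta_v$ over an orthonormal basis is the curvature of $\det V^*$. Put $u=\log\|\Lambda^rP\|^2$. By (\ref{idem}) we have $\theta_v\le dd^cu$ and $0\le u\le Cn^2$. For $j\le k$, (\ref{CLN}) gives
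$$\int_{\pi^{-1}X_{2R}}\omega_0^{r-1+j}\wedge\beta^{m-j}\le\binom{r-1+j}{j}\int_{X_{2R}}(dd^cu)^j\wedge\beta^{m-j}\le Cn^{3j}.$$
Let $M_j$ be the largest integral of $\Omega\wedge\beta^{m-j}$ over $\pi^{-1}X_{(2-j/k)R}$, where $\Omega$ runs through the products of $r-1+j$ of the forms $\omega_0,\dots,\omega_n$, with repetitions. Integration over the fibres gives $M_0\le C$. For $j\ge1$, the difference $\Omega-\omega_0^{r-1+j}$ is a sum of at most $n$ terms $dd^c\phi_i\wedge\Omega'$, where $\Omega'$ has one factor fewer. Insert a cut-off function and move $dd^c$ onto it. This gives $M_j\le Cn^{3j}+Cn^2M_{j-1}$. Hence the expectation of $\nu(W,R)$ is at most $M_k\le Cn^{3k}$.

By Markov's inequality and the Borel--Cantelli lemma, almost surely $\nu(W,2^l)\le l^2n(2^l)^{3k}$ for all large $l$. This proves the proposition.
\end{proof}

\subsection{A lower bound}
Choose a smooth projective compactification $\bar X$ whose boundary $D=\bigcup D_i$ has simple normal crossings, and such that $X\subset\Cz^N$ extends to a morphism $\bar X\to\Pz^N$. We recall from \cite{De} that the complex $\Omega^\bullet(\log D)(-D)$ computes $H_c^*(X,\Cz)$ with its Hodge filtration, and that its spectral sequence degenerates. Under Poincar\'e duality,
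\begin{equation}\label{dual}
F^kH^{2k}(X)=\big(F^{d+1}H_c^{2d}(X)\big)^\perp .
\end{equation}

\begin{proposition}\label{lower}
There is $\delta>0$, depending only on $X\subset\Cz^N$, such that every cycle $W$ whose class is not in $F^k$ satisfies $\nu(W,R)\ge R^\delta$ for all large $R$.
\end{proposition}
\begin{proof}
Put $t_i=-\log|s_i|^2\ge0$, where $s_i$ defines $D_i$ and the norm is smooth. Let $\omega$ be a Fubini--Study form on $\bar X$. We measure forms on $X$ in the metric $\omega'=\omega+\sum dt_i\wedge d^ct_i$.

Since $X$ is affine, the tautological line bundle is the image of an idempotent $P$ over $\Cz[X]$. By (\ref{idem}), $\omega\le dd^c\log\|P\|^2$. On $X_{4R}$ we have $t_i\le C\log R$ and $\pm dd^ct_i\le C\omega$. Hence
$$u=\sum t_i^2+C\log R\cdot\log\|P\|^2$$
satisfies $dd^cu\ge\omega'$ and $|u|\le C(\log R)^2$ there. By (\ref{CLN}), the $\omega'$-volume of $W\cap X_{2R}$ is at most $C(\log R)^{2d}\nu(W,4R)$.

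By (\ref{dual}), some class in $F^{d+1}H_c^{2d}(X)$ pairs nontrivially with $W$. Represent it by a form $\phi$ of holomorphic degree at least $d+1$ in the Dolbeault resolution of $\Omega^\bullet(\log D)(-D)$. Write $\phi=\phi_c+d\psi$, where $\phi_c$ has compact support in $X$ and $\psi$ lies in the same resolution. Near $D=\{\prod z_i=0\}$, the function $1+|x|^2$ is a smooth positive multiple of $\prod|z_i|^{-2a_i}$ with $a_i\ge1$. So $|\psi|\le C|x|^{-1/a}$ for $a=\max a_i$, and the differential of a cut-off function $\chi(|x|/R)$ is bounded. As $\phi$ vanishes on $W$, for large $R$ we get
$$0<\Big|\int_W\phi_c\Big|=\Big|\int_Wd\chi\wedge\psi\Big|\le CR^{-1/a}(\log R)^{2d}\,\nu(W,4R).$$
Any $\delta<1/a$ will do.
\end{proof}

\section{Determination of the image of the Chern character}
\subsection{Main theorems}
\begin{theorem}\label{mainK}
Let $X$ be a smooth affine variety. The image of
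$$\ch:K_0(\Cz[X]\otimes\cJ)\otimes\Qz\to H^{\rm ev}(X,\Qz)$$
is $\bigoplus_k\Hdg^k(X)$ for $\cJ=\cG$ and for $\cJ=\cK$. It is all of $H^{\rm ev}(X,\Qz)$ for $\cJ=\cL_p$, $1<p<\infty$.
\end{theorem}

\begin{theorem}\label{mainC}
Let $\gamma\in H^{2k}(X,\Qz)$, $k\ge1$. Then a positive multiple of $\gamma$ is the class of a cycle of finite order. Moreover, the following are equivalent:
\begin{itemize}
\item[(a)] $\gamma$ is a Hodge class;
\item[(b)] a positive multiple of $\gamma$ is the class of a cycle of polylogarithmic growth;
\item[(c)] a positive multiple of $\gamma$ is the class of a cycle of order zero.
\end{itemize}
\end{theorem}

The passage from a projective variety to an affine one loses nothing essential. Let $\gamma$ be a Hodge class on $Y$ and $Y'$ a smooth hyperplane section. If $\gamma$ is algebraic on $Y\setminus Y'$, then it is the sum of an algebraic class and the Gysin image of a Hodge class of $Y'$. By induction on the dimension and Stoll's theorem, the Hodge conjecture thus amounts to replacing polylogarithmic by bounded growth in (b), for classes that extend to a smooth compactification.

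\subsection{Proof of the main theorems}\label{secproof}
\begin{proposition}\label{exist}
For $\gamma\in\Hdg^k(X)$ there is $\eta\in K_0(\Cz[X]\otimes\cG)\otimes\Qz$ such that $\ch(\eta)$ equals $\gamma$ plus terms of degree greater than $2k$.
\end{proposition}
\begin{proof}
We use localizing motives of $\Cz$-linear categories, see \cite{CiT}, \cite{HSS}. The motive $U$ is a symmetric monoidal functor with $\map(U(\Cz),U(T))=K(T)$. The motive of a smooth projective variety is self-dual. The functor $HH^\Cz$ extends to an exact monoidal functor from motives to mixed complexes, and this extension induces the Chern character.

Let $D_J=\bigcap_{i\in J}D_i$, with $D_\emptyset=\bar X$. Let $\mathsf N$ be the total fibre of the cube $J\mapsto U(D_J)$ of restriction maps. By the Hochschild--Kostant--Rosenberg theorem,
$$HH^\Cz(\mathsf N)=\bigoplus_pR\Gamma\big(\bar X,\Omega^p(\log D)(-D)\big)[p],$$
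with the de Rham differential. Let $U_Q$ be the fibre of $U(\Lambda_Q)\to U(\cO(Q))$, and put
$$\mathbf K(Q)=\map(\mathsf N,U_Q)\otimes\Qz,\qquad C(Q)=HH^\Cz(\mathsf N)^*\otimes HH^\tp(\cO(Q)).$$
The Chern character followed by the trace maps $\mathbf K(Q)$ to $HN(C(Q))$. By self-duality and the first part of Theorem \ref{proj}, its fibre is the total cofibre of a cube with vertices $E(D_J;Q)$. By the second part, this fibre does not depend on $Q$.

Let $Q$ run through the real simplices $\Delta^n\subset\Cz^n$. The completed Hochschild chains of $\cO(\Delta^\bullet)$ are modules over this simplicial ring, whose $\pi_0$ is zero. So $|HC(C(\Delta^\bullet))|=0$, and $|HN(C(\Delta^\bullet))|=HP(C(\pt))$ by homotopy invariance of $HP^\tp$. We obtain a homotopy cartesian square
\begin{equation}\label{square}
\begin{array}{ccc}
\mathbf K(\pt)&\longrightarrow&|\mathbf K(\Delta^\bullet)|\\
\downarrow&&\downarrow\\
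HN(C(\pt))&\longrightarrow&HP(C(\pt)).
\end{array}
\end{equation}
Here $HP_0(C(\pt))=\prod_jH_c^{2j}(X)^*$. By degeneration, the image of $HN_0(C(\pt))$ is the annihilator of $HN_2(\mathsf N)=\prod_jF^{j+1}H_c^{2j}(X)$.

A real analytic simplex in a projective variety $Y$ determines a morphism ${\rm Spec}\,\cO(\Delta^n)\to Y$. With the class $b_d$ of Corollary \ref{bott}, we get a map
$$U(Y)\to U(\cO(\Delta^n))\xrightarrow{b_d}U(\cO(\Delta^n))\otimes U_\pt[2d]\to U_{\Delta^n}[2d],$$
natural in $Y$ and $n$. Real analytic simplices compute the homology of a complex manifold, since subdivision and the prism operator preserve them. Passing to total cofibres over the $D_J$, we obtain a homomorphism
$$H^{2k}(X,\Qz)=H_{2d}(\bar X,D;\Qz)\to\pi_0|\mathbf K(\Delta^\bullet)|.$$
Its Chern character is given by pulling back forms to simplices and multiplying by $\ch(b_d)$. So it sends $\gamma$ to a nonzero multiple of the functional $\int_\gamma$ on $H^{2d}_c(X)$. By (\ref{dual}), this functional lies in the image of $HN_0$. By (\ref{square}), it is the Chern character of some $f\in\pi_0\mathbf K(\pt)$.

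The diagonal is closed in $X\times\bar X$ and does not meet $X\times D$. Its structure sheaf therefore defines a map $\Delta_X:U(\Cz)\to U(X)\otimes\mathsf N$. The lowest term of its Chern character is the Thom class of the diagonal in $H^{2m}(X\times\bar X,X\times D)$, and the slant product with this class is Poincar\'e duality. Put
$$\eta=(1\otimes f)\circ\Delta_X\in K_0(\Cz[X]\otimes\cG)\otimes\Qz.$$
The cyclic Chern character of $\eta$ then begins with $c\gamma$ for some $c\in\Cz^\times$.

On the closure $Z$ of $X_R$ we have $K_0(\cG(Z))=K_0(\cO(Z))$, by approximation with finite matrices. So the cyclic and topological Chern characters agree up to powers of $2\pi i$, as they do for vector bundles. The topological one is rational. Hence, unless $\gamma=0$, it begins with a nonzero rational multiple of $\gamma$, and we rescale $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainK}]
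Let $\cJ$ be $\cG$ or $\cK$. By Propositions \ref{cycles} and \ref{lower}, all Chern classes of elements of $K_0(\Cz[X]\otimes\cJ)$ are Hodge classes. Hodge classes form a ring, so the image of $\ch$ lies in $\bigoplus\Hdg^k(X)$. Equality follows from Proposition \ref{exist} by descending induction on $k$, the case $k=0$ being trivial.

Now let $\gamma\in H^{2k}(X,\Qz)$ be arbitrary. Let $\tau$ generate $H^{2k}((\Cz^\times)^{2k},\Qz)$. It lies in $F^{2k}$, so $\gamma\times\tau$ is a Hodge class of degree $4k$ on $X\times(\Cz^\times)^{2k}$. Apply Proposition \ref{exist} and restrict to the torus $T=(S^1)^{2k}$. We get a rational class over $\Cz[X]\hot C^\infty(T)\hot\cL_p$ whose Chern character begins with $\gamma\times\tau$. In this paragraph $\hot$ is the projective tensor product.

By \cite[Theorem 6.2.1]{CT}, $K_0(A\hot\cL_p)=kk_0^{\cL_p}(\Cz,A)$ for every locally convex algebra $A$. The Toeplitz extensions and Bott periodicity give an element of $kk_0^{\rm alg}(C^\infty(T),\Cz)$, hence a natural map
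$$K_0(A\hot C^\infty(T)\hot\cL_p)\to K_0(A\hot\cL_p).$$
When $A$ is the algebra of continuous functions on a compact subset of $X$, this is integration over $T$ in topological $K$-theory. For $A=\Cz[X]$ we therefore obtain a class whose Chern character begins with a nonzero multiple of $\gamma$. Descending induction finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainC}]
By Theorem \ref{mainK} there are an integer $l>0$ and a class $\eta\in K_0(\Cz[X]\otimes\cL_2)$ with $\ch(\eta)=(-1)^{k-1}l\gamma$. If $\gamma$ is a Hodge class, $\eta$ can be taken over $\cG$. Then $c_k(\eta)=(k-1)!\,l\gamma$. Proposition \ref{cycles} gives the first assertion and shows that (a) implies (b). Clearly (b) implies (c), and (c) implies (a) by Proposition \ref{lower}.
\end{proof}

\begin{corollary}
The functor $K_0(?\hot\cK)$ is not diffotopy invariant on the category of locally convex algebras.
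\end{corollary}
\begin{proof}
It is half-exact and $\cK$-stable. If it were diffotopy invariant, it would factor through $kk^{\rm alg}$ by the universal property in \cite{Cu}. The integration over $T$ above would then be available for $\cK$, and every rational class of even degree would be a Hodge class. But for the square of a once punctured elliptic curve, $H^2$ has dimension four and $F^1H^2$ has dimension three.
\end{proof}

\end{document}
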